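# Cusp formation in the stable regime of the Muskat problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct smooth solutions of the two-phase Muskat problem on the whole plane that form a cusp in finite time without overturning. The interface is a graph, with the heavier fluid below, up to and including the singular time $T$. The curvature at its tip grows like $2(T-t)^{-5}$, and the final profile is $-|x|^{2/3}$ to leading order. The result holds in a homogeneous medium and for every horizontal permeability jump.

## 1. The result

Two incompressible fluids of equal viscosity fill a porous plane, with the heavier one below the graph $y=f(x,t)$. The permeability may jump across the line $y=-h_2<0$. Let $\mathcal K\in(-1,1)$ be the difference of the upper and lower permeabilities divided by their sum. After rescaling time, the contour equation of Berselli, Córdoba and Granero-Belinchón [2] is

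$$
f_t=\partial_x\psi,\qquad \psi(x)=\frac1\pi\,\mathrm{PV}\!\int\arctan\frac{f(x)-f(x')}{x-x'}\,dx'+\Psi_{\mathcal K}(x,f(x)),\tag{1}
$$

where

$$
\Psi_{\mathcal K}(x,y)=\frac1{4\pi}\int\varpi(x')\log\frac{(x-x')^2+(y+h_2)^2}{1+x'^2}\,dx',\qquad
\varpi(x)=\frac{2\mathcal K}\pi\,\mathrm{PV}\!\int\frac{(x-x')\,dx'}{(x-x')^2+(h_2+f(x'))^2}.
$$

The case $\mathcal K=0$ is the classical Muskat equation. Every smooth graph satisfies the Rayleigh–Taylor condition. This is the *stable regime*, in which (1) is parabolic.

**Previous results.** Equation (1) is locally well posed [8, 2]. Solutions are global under slope or smallness conditions [3, 10, 1, 16]. For $\mathcal K=0$ they stay smooth while the slope is bounded and uniformly continuous [7]. The known singularities are the following; see also the survey [13].

- A graph can overturn [6], also when the permeability jumps [2, 12]. The interface is still an analytic curve when this happens, and it can become a graph again [9].
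- The curve can lose smoothness in the ill-posed unstable regime [17, 4].
- With only one fluid, a smooth boundary that is not a graph can touch itself [5]. With two fluids, contact of smooth arcs is excluded [11].
- On the half-plane, Zlatoš [18] proved stable-regime blow-up for interfaces that touch the impermeable bottom.

To my knowledge, it was not known for any $\mathcal K$ whether the interface *curve* can become singular on the whole plane without first leaving the stable regime. We show that it can.

**Theorem 1.** *Let $h_2>0$ and $|\mathcal K|<1$. For every sufficiently small $T>0$ there is an even $f_0\in C_c^\infty(\mathbb R)$ whose solution of (1) is smooth on $\mathbb R\times[0,T)$, satisfies $f\ge-h_2/2$ and $|f_t|\le C$, and has the following properties.*

1. *With $\tau=T-t$,*
$$
f_{xx}(0,t)=-2\tau^{-5}\bigl(1+O(\tau^{1/5})\bigr),\qquad \|f_x(t)\|_{L^\infty}=3^{-1/2}\tau^{-5/4}\bigl(1+O(\tau^{1/5})\bigr).
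$$
2. *As $t\uparrow T$, $f(t)$ converges uniformly, and smoothly away from $x=0$, to a function $f_T$ with*
$$
f_T(x)=f_T(0)-|x|^{2/3}+O(|x|^{0.99})\qquad(x\to0).
$$

The limiting curve has a cusp. It violates the chord-arc condition and has no regular $C^1$ parametrization. No boundary or external force is involved.

The question of stable-regime singularities on the plane is posed in [18] with the further requirement that the slope stay bounded. Our slope is unbounded as $t\uparrow T$, so that stronger version remains open. The data are selected by tuning seven parameters, and we make no stability claim.

**Outline.** The curves $x=as+s^3$, $y=-s^2$ are smooth graphs for $a>0$ and have a cusp for $a=0$. They are familiar from the ill-posed one-phase Hele-Shaw problem with suction [15]. In the two-phase problem they are steady near the tip, up to a velocity field that is analytic uniformly in $a$. Small disturbances travel toward the tip, and on arrival they change $a^2$. We choose an incoming disturbance that gives $a^2\approx(T-t)^5$.

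Section 3 proves high-order estimates that are uniform as the cusp forms. Section 4 reduces (1) to an explicit linear model, which Sections 5 and 6 analyze in Fourier variables. Section 7 selects the data by a degree argument, in the spirit of the type II blow-up constructions of Herrero and Velázquez [14].

## 2. Set-up

**Local theory.** We use the following standard facts. If $f_0\in H^\infty$ and $\inf f_0>-h_2$, then (1) has a unique maximal solution in $H^\infty$. It depends continuously on $f_0$. It continues as long as its Sobolev norms stay bounded and it stays away from $-h_2$. Existence and uniqueness are in [8] and [2, Theorem 1]. Persistence of regularity and continuous dependence follow in the usual way from the energy and difference estimates there. Evenness is preserved, and for even $f$ the function $\Psi_{\mathcal K}$ is odd in $x$.

Suppose $f\ge-h_2/2$ is bounded in $L^2\cap L^\infty$. Subtracting the kernel with $f=0$ shows that $\varpi$ is bounded in $L^2$. Since $\nabla\Psi_{\mathcal K}$ consists of Poisson integrals of $\varpi$ and its Hilbert transform,

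$$
\sup_{y\ge-h_2/2}|\nabla^j\Psi_{\mathcal K}(\cdot,y)|\ \text{ is bounded in }L^2\cap L^\infty\qquad(j\ge1).\tag{2}
$$

**Conventions.** Implied constants may depend on $h_2$, $\mathcal K$ and the number of derivatives. They never depend on $t$, $T$ or the parameter $p$ below. Fix

$$
\kappa=10^{-2},\quad\varepsilon=10^{-4},\quad\gamma=4-\kappa-\varepsilon,\quad\gamma_1=4-0.95\kappa,\quad\beta=\tfrac{11}2-3\kappa,\quad A=-\tfrac{10\pi}3 .
$$

Let $\chi$ be smooth, even, nonincreasing on $\mathbb R_+$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$.

**Reference profile.** Put $a=\tau^{5/2}$ and $\ell=a^{1/2}=\tau^{5/4}$. Define $s=s(x,t)$, $f_*$ and $v$ by

$$
x=g(s):=as+s^3,\qquad f_*=\chi(x/100)\,(40-s^2)\ge0,\qquad v=f-f_* .
$$

**Scales.** We use three weights $b\le\rho\le\lambda$:

$$
b=\min(|s|,1)+a,\qquad\rho=\min(|s|,1)+\ell,\qquad\lambda=\min(|s|,1)+\tau .
$$

Let $r(x,t)>0$ be smooth and even. We take $r=|x|$ for $a^2\le|x|\le1$, and $r=a^2r_0(x/a^2)$ with a fixed $r_0$ for $|x|\le a^2$. For $|x|\ge1$ it is independent of $t$, and it equals $2$ for $|x|\ge3$. Set

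$$
D=r\partial_x,\qquad\theta=\int_0^x\frac{dx'}{r},\qquad\alpha=r/b^2 .
$$

Then $D=\partial_\theta$, and

$$
r\sim\rho^2b,\qquad b^2\lesssim\alpha\lesssim1,\qquad\lambda^5\lesssim r\lesssim\alpha^2,\qquad\rho\gtrsim\lambda^{5/4}.\tag{3}
$$

We have $\alpha\sim1$ when $|x|\lesssim a^2$ or $|x|\gtrsim1$. For $|s|\le4$, bounds on the derivatives $D^j$ are equivalent to bounds on $b^j\partial_s^j$.

A *block* is a $\theta$-interval $I=[m,m+1]$ with $m\in\mathbb Z$, and $I^*$ is the concentric interval of length $10$. Each weight is comparable to a constant on $I^*$.

Call $F$ *tempered* if $|D^jF|\le C_j\lambda^{-C}$ for all $j\ge0$, with $C$ independent of $j$. The Landau–Kolmogorov inequality gives:

> **(I)** If $F$ is tempered and $|F|\le W$ on a block, where $W\gtrsim\lambda^{C}$, then $|D^jF|\lesssim\lambda^{-\varepsilon}W$ there for every $j$.

**Initial data.** For $p\in\mathbb R^7$ with $|p|<T^{-\varepsilon}$, define

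$$
\Theta^p(u)=\Bigl[A(u-T)^4+\sum_{j=0}^4\frac{p_j}{j!}T^{4-j}(u-T)^j\Bigr]\bigl(1-\chi(uT^{-5/4})\bigr)\chi\Bigl(\frac u{2T}\Bigr),
$$

$$
\mu^p(s)=\frac1{2\pi}\int_0^\infty\Theta^p(u)\cos\frac{2s}u\,du+\frac{T^5}{2\pi}p_5+\frac T{3\pi}p_6s^4,\qquad v(g(s),0)=\chi(s/2)\frac{\mu^p(s)}{g_s(s)}.\tag{4}
$$

The integral is a sum of Schwartz bumps of dyadic widths $u\in[T^{5/4},4T]$ and heights $O(T^{4-\varepsilon}u)$. Hence $f_0\in C_c^\infty$, and $|D^jv(\cdot,0)|\lesssim T^{1-\varepsilon}$ for all $j\ge0$.

**Bootstrap quantity.** With $e=\lambda^{4-\kappa}\rho^{-3}$ and a small fixed $\varepsilon_0>0$, let

$$
B(t)=\max_{1\le j\le4}\,\sup_x\frac{|D^jv|}{b^2\min(e,\varepsilon_0)}+\frac1{\varepsilon_0}\|v\|_{L^2(|x|\ge1)} .
$$

For $0<x\le1$, a direct computation gives

$$
\frac{x\,\partial_x^2f_*}{\partial_xf_*}=-\frac13+\frac{4a^2}{3(a+3s^2)^2}.
$$

So if $\varepsilon_0$ is small and $B\le1$, then $f\ge-h_2/2$, $f$ is bounded in $L^2\cap L^\infty$, and $|D^jf|\lesssim b^2$ for $1\le j\le4$. Moreover,

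$$
-Df\sim b^2,\qquad xf_{xx}/f_x\ge-\tfrac25\qquad(a^2\le x\le1).\tag{5}
$$

## 3. Uniform regularity

**Lemma 2.** *Suppose $B\le1$ on $[0,t_1]$, where $t_1<T$. On this interval, $\int|D^nf|^2r\,dx\le C_n$ for every $n\ge4$, the functions $f$ and $f_t$ are tempered, and $f_t$ is bounded in $L^2\cap L^\infty$.*

*Proof.* Put

$$
\eta=D^nf,\qquad E=\int\eta^2r^2d\theta,\qquad w=r\alpha^2,\qquad Y_\sigma^2=\sum_Iw_I\|f\|^2_{H^\sigma(I^*)},
$$

with Sobolev norms taken in $\theta$. Then $Y_0\lesssim1$, and $E\lesssim Y_n^2$ by (3).

The function $r$ depends on time only where $|x|\le a^2$, and there $r^2/\tau\lesssim w$. Therefore

$$
\tfrac12\dot E=\int\eta\,L(r\psi)\,d\theta+O(Y_n^2),\qquad L=r^2D^nr^{-1}Dr^{-1}.
$$

The operator $L$ is monic of order $n+1$, and its coefficients have bounded derivatives.

We use the chain rule in the following form. Suppose $DU$ and $D^2U$ are bounded on a block. Suppose every derivative of $\Phi(\theta,U)$ containing a $U$-derivative is $O(M)$ along the graph of $U$. By the Gagliardo–Nirenberg inequality,

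$$
D^{n+1}[\Phi]=\partial_\theta^{n+1}\Phi+\Phi_UD^{n+1}U+(n+1)D[\Phi_U]\,D^nU+O_{L^2}(M\|U\|_{H^{n-1}}).\tag{6}
$$

For $1\le j\le n$ we have $D^j[\Phi]=\partial_\theta^j\Phi+\Phi_UD^jU$ with the same error. We call the terms $\partial_\theta^j\Phi$, $j\geq 0$, *pure*. The pure terms of $L(r\psi)$ below are $O(r^2)$ for $|x|\le10$ and bounded in $L^2$ elsewhere. They contribute $O(E^{1/2})$.

Write $h=\theta-\theta'$, $\delta F=F(x)-F(x')$ and $f^h=\delta f/h$. Note that

$$
\int_{|h|\le2}\|f^h\|_{H^m(I)}^2dh\lesssim\|f\|^2_{H^{m+1/2}(I^*)}.
$$

Let $\chi_*$ be an even cutoff with bounded $D$-derivatives, supported in $a^2\le|x|\le1$ and equal to $1$ on $2a^2\le|x|\le\frac12$. Split $\psi=\psi_1+\psi_2+\psi_3$ by inserting cutoffs in the integral in (1):

- $\psi_1$ has the cutoff $\chi(\theta-\theta')$;
- $\psi_2$ has the cutoff $\chi(\theta+\theta')\chi_*(x)\chi_*(x')\mathbf 1_{xx'<0}$;
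- $\psi_3$ is the rest, including $\Psi_{\mathcal K}$.

*Nearby points on the same side.* Let $\Delta=\delta f/\delta x$ and $U=\alpha_I\Delta$. By (5), $U^2+\alpha_I^2\gtrsim1$, so the $U$-derivatives of $\arctan(U/\alpha_I)$ are $O(\alpha_I)$. Apply (6) at fixed $h$, with $M=r^2\alpha$ and $\|U\|_{H^m}\lesssim b^{-2}\|f^h\|_{H^m}$. Up to pure terms,

$$
L(r\psi_1)=\int K\,\frac{\delta D\eta}{h}\,d\theta'+O_{L^2(I)}\bigl(w\|f\|_{H^{n+1/2}(I^*)}\bigr),\qquad K=\frac{\chi(h)}\pi\,\frac{r(x)r(x')\,h}{\delta x\,(1+\Delta^2)} .
$$

The kernel $K$ is symmetric and nonnegative. It satisfies $K\sim w$ for $|h|\le1$ and $|\nabla_{\theta,\theta'}K|\lesssim w$. Symmetrizing and integrating by parts,

$$
\iint K\eta\frac{\delta D\eta}h=\frac14\iint(\delta\eta)^2(\partial_\theta-\partial_{\theta'})\frac Kh-\frac12\iint\frac{\delta(\eta^2)}h(\partial_\theta+\partial_{\theta'})K .
$$

The leading term is $-\frac12\iint K(\delta\eta/h)^2$. Thus $\psi_1$ contributes at most $-cY_{n+1/2}^2+CY_nY_{n+1/2}+CE^{1/2}$.

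*Nearby points on opposite sides.* This term cannot be treated as an error, and we show that it has a good sign. By evenness take $x,x'>0$, and put

$$
P=\frac{\delta f}{x+x'},\qquad\chi_2=\chi(h)\chi_*(x)\chi_*(x'),\qquad m=xx'(x+x').
$$

Let $D$ act at fixed $h$. Here $r=x$, so $L=(D-2)^n(D-1)$, $Dm=3m$ and $\delta\eta=(x+x')(D+1)^nP$. Since $P$ is antisymmetric,

$$
\int_{x>0}\eta\,L(r\psi_2)\,d\theta=\frac1{2\pi}\iint m\,(D+1)^nP\;D^n(D+1)[\chi_2\arctan P]\,d\theta\,dh .
$$

Write $P_j=D^jP$ and $\Gamma=(1+P^2)^{-1}$. The top-order terms with no derivative on $\chi_2$ are

$$
m\chi_2\bigl[\Gamma P_{n+1}P_n+n\Gamma P_{n+1}P_{n-1}+\bigl((n+1)D\Gamma+\Gamma\bigr)P_n^2\bigr].
$$

Integrate by parts once in every term containing $P_{n+1}$. The coefficient of $m\chi_2P_n^2$ becomes

$$
(n+\tfrac12)(D\Gamma-\Gamma)=-(n+\tfrac12)\,\Gamma\Bigl(1+\frac{2PP_1}{1+P^2}\Bigr).
$$

By Cauchy's mean value theorem and (5), $P_1/P=\delta(xf_x-f)/\delta f\ge-\frac25$. So this coefficient is negative.

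For the other terms, write $P=(h/\alpha_I)U$, so that $|U|\sim1$. Formula (6) applies with $M=\min(1,\alpha_I/|h|)$. On a block, the lower-order terms are therefore

$$
O\bigl(r^3\|U\|_{H^n}\|U\|_{H^{n-1}}\bigr)=O\bigl(w\|f^h\|_{H^n}\|f^h\|_{H^{n-1}}\bigr).
$$

The terms $m(D\chi_2)\Gamma P_n^2$ occur only where $\alpha\sim1$, and they total $O(Y_n^2)$. Thus $\psi_2$ contributes at most $CY_nY_{n+1/2}+CE^{1/2}$.

*Distant points.* Write $\psi_3=\Psi(\theta,f)$ by replacing $f(x)$ with a variable $y$. We claim that, at $y=f(x)$,

$$
|\partial_\theta^i\Psi|\lesssim r,\qquad|\partial_\theta^i\partial_y^j\Psi|\lesssim r\alpha b^{-2j}\quad(j\ge1).\tag{7}
$$

For $\Psi_{\mathcal K}$ this follows from (2), oddness and $b^2\lesssim\alpha$. (For large $|x|$ only derivatives of $\Psi$ are used.)

For the integral, first let $|x|\le\frac12$. The set $|\theta'|\le|\theta|+3$ has $x'$-measure $O(r)$. On it $|\delta x|\lesssim r$, while the two points of the curve are at distance $\gtrsim b^2$ on the support of the cutoff. The $y$-derivatives of the kernel are odd in $\delta x$, so they are $O(rb^{-2j-2})$. This gives (7) for that set.

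On the remaining set, pair $x'$ with $-x'$. The paired kernel is odd in $x$, and the distance between the points is $\gtrsim d:=b(x')^2+|x'|$. Its derivatives are $O(rd^{-j-1})$ for $j\ge1$ and $O(r\min(d,1)d^{-2})$ for $j=0$. Over this set $\int d^{-2}dx'\lesssim\alpha b^{-2}$ and $\int\min(d,1)d^{-2}dx'\lesssim1$. This proves (7).

For $|x|\ge\frac12$ all weights are comparable to $1$, and (7) is immediate. For $|x|\ge10$ and $i\ge1$, the integral's contribution to $\partial_\theta^i\Psi$ is $O\bigl(|f|+|f|*(1+x^2)^{-1}\bigr)$, which is bounded in $L^2$.

Now (6), with $U=f/b_I^2$, gives $L(r\psi_3)=r\Psi_yD\eta+O_{L^2(I)}(w\|f\|_{H^n})$ up to pure terms. Since $|D(r\Psi_y)|\lesssim w$, this contributes $O(Y_n^2+E^{1/2})$.

*Conclusion.* We have shown that $\dot E\le-cY_{n+1/2}^2+CY_nY_{n+1/2}+CY_n$. Interpolating $Y_n$ between $Y_0$ and $Y_{n+1/2}$ gives $\dot E\le C_n$. Hence $E\le C_n$ and $|D^jf|\lesssim r^{-1}$.

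The same decomposition gives $|D\psi|\lesssim r$, and it bounds $D\psi$ in $L^2(|x|\ge1)$. It also gives $\|D^nf_t\|_{L^2(I)}\lesssim1+r^{-1}\|f\|_{H^{n+2}(I^*)}\lesssim r^{-2}$. ∎

In particular, the solution cannot break down before time $T$ while $B\le1$. By time integration and (I), as long as $B\le1$,

$$
\|v\|_{L^2\cap L^\infty}\lesssim T^{1-\varepsilon},\qquad|D^jv|\lesssim\lambda^\gamma b^2\rho^{-3}\quad(j\ge1).\tag{8}
$$

## 4. Reduction to a linear model

Assume $B\le1$. From now on, time derivatives of functions of $s$ are taken at fixed $s$. Define

$$
c(t)=v(g(\tau),t),\qquad\tilde v(s)=v(g(s),t)-c(t),\qquad\mu=\chi(s)\,g_s\,\tilde v .
$$

Lemma 2 and (8) give $|\dot c|\lesssim1$ and

$$
|\tilde v|\lesssim\lambda^\gamma/\rho,\qquad|\mu|\lesssim\lambda^\gamma\rho,\qquad|\partial_s^j\mu|\lesssim\lambda^\gamma b^{2-j}/\rho\quad(j\ge1).\tag{9}
$$

For $\operatorname{Im}\omega\le0$, with boundary values taken from below, let

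$$
\Xi(\omega)=\frac1\pi\int\frac{\mu(\sigma)\,d\sigma}{\omega-\sigma},\qquad
\mathcal M\Xi=\operatorname{Im}\Xi[s,-s-ia]+\tfrac12\operatorname{Re}\bigl(s\Xi'(s)-\Xi(s)\bigr).
$$

Square brackets denote divided differences.

**Lemma 3.** *There are bounded functions $c_1(t),c_2(t)$ such that, for all $s\in\mathbb R$,*

$$
\mu_t=\partial_s\bigl(\mathcal M\Xi-\tfrac53\tau^4s+c_1g+c_2s^5+\mathcal R\bigr),\qquad|\partial_s^j\mathcal R|\lesssim\frac{(|s|+\tau)^\beta}{(|s|+a)^j}\quad(j\ge0).\tag{10}
$$

*Proof.* We first record an expansion. For $|\omega|\le1$ and $\operatorname{Im}\omega\le0$,

$$
\Xi=i\mu(0)+d_1\omega+d_3\omega^3+\Xi_1,\qquad|\Xi_1^{(j)}|\lesssim(|\omega|+\tau)^{\gamma-\varepsilon}(|\omega|+a)^{1-j},\tag{11}
$$

where $d_1,d_3$ are real and bounded. To see this, write

$$
\Xi-i\mu(0)=\frac2\pi\int_0^\infty\frac{\omega\,(\mu(\sigma)-\mu(0))}{\omega^2-\sigma^2}\,d\sigma,\qquad d_j=-\frac2\pi\int_\tau^\infty\frac{\mu(\sigma)-\mu(0)}{\sigma^{j+1}}\,d\sigma ,
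$$

and use (9). The range $\sigma\lesssim|\omega|+a$ is estimated by rescaling. The range from there to $|\omega|+\tau$ costs a logarithm. Beyond that, the kernel minus its first two Taylor terms is $O(|\omega|^5\sigma^{-6})$, which suffices since $\gamma<4$.

For $|s|\le 2$ we have $g_s\,(\partial_tf_*)(g)=2\dot as^2$, and $\frac23a\dot a=-\frac53\tau^4$. Hence

$$
\partial_t(g_s\tilde v)=\partial_s\bigl[\psi+\dot as\tilde v-(\dot c+\tfrac23\dot a)g-\tfrac53\tau^4s\bigr].
$$

Work in a small fixed interval $|s|\le s_0$. Call a function *negligible* if it equals $c_1g+c_2s^5+O(\lambda^{\beta+\varepsilon})$ with bounded $c_i(t)$. The term $\dot as\tilde v=O(\lambda^{\gamma+3/2})$ is negligible.

It suffices to show that $\psi-\mathcal M\Xi$ is negligible. Indeed, define $\mathcal R$ by (10) and $\mathcal R(0)=0$. It is tempered near $0$ by Lemma 2 and (11), so (I) gives the derivative bounds. For $|s|\gtrsim1$ we simply have $\partial_s^j\mathcal R=O(|s|^{5-j})$.

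Since $a|s|^3\le\lambda^{11/2}$ and $|g\tilde v|\lesssim\lambda^{\gamma+2}$, Taylor's formula gives:

> **(N)** If $\Phi(x,y)$ is odd in $x$ and has bounded derivatives near $0$, then $\Phi(g,-s^2)$ and $\Phi(g,-s^2+\tilde v)$ are negligible.

This disposes of $\Psi_{\mathcal K}$ and of the part $|x'|>g(1)$ of the integral in (1). Put

$$
Z(s)=g(s)-is^2,\qquad\zeta=\frac{i(\tilde v(s)-\tilde v(\sigma))}{Z(s)-Z(\sigma)} .
$$

We have $|\partial_s\tilde v|\le C\varepsilon_0b$, and $\tilde v$ is even, so $|\zeta|\le C\varepsilon_0\le\frac12$. The rest of $\psi$ is

$$
\frac1\pi\int_{-1}^1\Bigl\{\arg\frac{Z(s)-Z(\sigma)}{s-\sigma}+\operatorname{Im}\zeta+\operatorname{Im}\bigl[\log(1+\zeta)-\zeta\bigr]\Bigr\}g_s(\sigma)\,d\sigma=:\psi^{(0)}+\psi^{(1)}+\psi^{(2)} .
$$

The cubic $Z(\cdot)-Z(s)$ has roots $s$, $\iota=-s-i\xi$ and $\iota_2=i+i\xi$, where

$$
\xi=a+s^2+is\xi-\xi^2=(a+s^2)(1+O(b)).
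$$

In particular, $\operatorname{Im}\iota<0$.

*The term $\psi^{(0)}$.* Consider

$$
\mathcal C(z)=\frac1\pi\int_{-1}^1\frac{g_s(\sigma)\,d\sigma}{z-Z(\sigma)}\qquad\text{at }z=Z(s-i0).
$$

We may deform $[-\frac12,\frac12]$ to the upper semicircle without crossing a root. So $\mathcal C$ extends to a bounded holomorphic function on a fixed disc about $0$, uniformly in $a$. Its real part is odd in $x$. Differentiating in $s$ shows that $\psi^{(0)}=\operatorname{Im}\int_0^{Z(s)}\mathcal C\,dz-g$. This is negligible by (N).

*The term $\psi^{(1)}$.* At $z=Z(s-i0)$,

$$
\psi^{(1)}=\tilde v\operatorname{Re}\mathcal C(z)-\operatorname{Re}\frac1\pi\int_{-1}^1\frac{\mu\,d\sigma}{z-Z(\sigma)} .
$$

The first term is $O(|g\tilde v|)$. By (N) we may extend the integral to $\mathbb R$. Expand its kernel in partial fractions. The contribution of $\iota_2$ is holomorphic in $z$ near $0$, so it is negligible by (N). What remains is

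$$
\mathcal T\Xi=-\operatorname{Re}\Bigl(\frac{\Xi(s)}{Z'(s)}+\frac{\Xi(\iota)}{Z'(\iota)}\Bigr)=-\operatorname{Re}\Bigl(\frac{\Xi(\omega)}{\omega-\iota_2}\Bigr)[s,\iota].
$$

For $\Xi=i,\omega,\omega^3$, the sum in parentheses is $\frac1{2\pi i}\oint_{|\omega|=1/2}\Xi\,d\omega/(Z(\omega)-z)$, so $\mathcal T\Xi$ is negligible by (N). For these three functions $\mathcal M\Xi$ equals $0$, $0$ and $g$. It remains to treat $\Xi_1$.

Consider the nodes $s$, $-s$, $\iota$ and $\iota_0=-s-ia$. By (11), divided differences of $\Xi_1$ of order $j$ at these nodes are $O(\lambda^{\gamma-\varepsilon}b^{1-j})$. The last three nodes lie within $O(\rho^2)$ of each other, and $\iota-\iota_0=-is^2+O(\rho^2b)$. Also $(\omega-\iota_2)^{-1}=i+\omega+O(\rho^2)$ for $|\omega|\lesssim b$. Therefore

$$
\mathcal T\Xi_1=\operatorname{Im}\Xi_1[s,\iota_0]-s^2\operatorname{Re}\Xi_1[s,-s,-s]-\operatorname{Re}(\omega\Xi_1)[s,-s]+O(\lambda^{\gamma-\varepsilon}\rho^2).
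$$

Since $\Xi_1(-s)=-\overline{\Xi_1(s)}$, the third term vanishes and the second equals $\frac12\operatorname{Re}(s\Xi_1'-\Xi_1)$. So $\psi^{(1)}-\mathcal M\Xi$ is negligible.

*The term $\psi^{(2)}$.* Let $\delta$ now denote differences between $s$ and $\sigma$. Taylor's formula in the vertical variable gives

$$
\bigl|\operatorname{Im}[\log(1+\zeta)-\zeta]\bigr|\lesssim|\delta\tilde v|^2\,|\delta g|\,|\delta Z|^{-3}.
$$

First let $|\sigma|\le10\lambda$. Let $b_\pm$ and $\rho_\pm$ be the larger and smaller values of the weights at $s$ and $\sigma$.

- If $b_+\ge4b_-$, then $|\delta\tilde v|\lesssim\lambda^\gamma b_+^2\rho_+^{-2}\rho_-^{-1}$, $|\delta g|\lesssim\rho_+^2b_+$ and $|\delta Z|\gtrsim b_+^2$. The integrand, including $g_s(\sigma)$, is $O(\lambda^{2\gamma}\rho^{-2}b_+^{-1})$.
- If $b_+\le4b_-$, then $|\zeta|\lesssim\lambda^\gamma\rho^{-3}$ and $|\delta g|/|\delta Z|\lesssim\rho^2/(\rho^2+|s+\sigma|)$.

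Together these contribute $O(\lambda^{2\gamma}\rho^{-2}|\log\lambda|)=O(\lambda^{2\gamma-5/2}|\log\lambda|)$, which is negligible.

For $\sigma\ge10\lambda$, add the integrands at $\pm\sigma$. Regard the sum as a function of $z=x+iy=Z(s)$ and $V=\tilde v(s)$. It is odd in $x$ and harmonic on $|z|\le\sigma^2/2$. Replacing $V$ by $0$ costs

$$
|xV|\int_{10\lambda}^1(|V|+\sigma^{\gamma-1})\sigma^{-4}d\sigma\lesssim\lambda^{2\gamma-2}.
$$

For $V=0$ the sum equals $q_1(\sigma)x+q_2(\sigma)xy+O(|x||z|^2\sigma^{2\gamma-10})$, with $|q_1|\lesssim\sigma^{2\gamma-6}$ and $|q_2|\lesssim\sigma^{2\gamma-8}$. Its integral is

$$
x\int_{10\tau}^1q_1+xy\int_{10\tau}^1q_2+O(\lambda^{2\gamma-2}).
$$

Both coefficients are bounded, so this is negligible. ∎

## 5. Fourier variables and the seven modes

For $k>0$ put

$$
u=\frac2k,\qquad\Theta(u,t)=k^2\hat\mu(k,t),\qquad J=\frac12\int_k^\infty e^{-a(k'-k)/2}\hat\mu(k')\,dk' ,
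$$

where $\hat\mu=\int\mu e^{-iks}ds$. Then

$$
\hat\mu=aJ-2J_k,\qquad\mu(s)=\frac1{2\pi}\int_0^\infty\Theta\cos\frac{2s}u\,du .\tag{12}
$$

We have $\Xi(\omega)=\frac i\pi\int_0^\infty\hat\mu e^{-ik\omega}dk$. Inserting (12) and integrating by parts gives

$$
\operatorname{Im}\Xi[s,-s-ia]=-\frac1\pi\int_0^\infty(1-e^{-ak})J\sin ks\,dk .
$$

So the Fourier transform of $\partial_s\mathcal M\Xi$ is the even function $-\frac12\partial_k(k^2\hat\mu)-k(1-e^{-ak})J$. Polynomials do not contribute for $k>0$, and (10) becomes

$$
\Theta_t-\Theta_u=-k^3(1-e^{-ak})J+G,\qquad G=k^2\widehat{\mathcal R_s}.\tag{13}
$$

We need an elementary fact. Let $W$ be nondecreasing with $W(2u)\lesssim W(u)$. Suppose $|\partial_s^jF|\lesssim W(|s|+a)(|s|+a)^{-j}$ for all $j$. Then $|(k\partial_k)^j\hat F|\lesssim uW(u)$. Indeed, the dyadic piece of $F$ at scale $d=2^ma$ contributes $O(dW(d)(1+kd)^{-N})$ for every $N$.

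Applying this to $\mu_s$ and $\mathcal R$ gives

$$
|(u\partial_u)^j\Theta|\lesssim(u+\tau)^\gamma\frac u{u+\ell},\qquad|(u\partial_u)^jG|\lesssim\frac{(u+\tau)^\beta}{u^2}.\tag{14}
$$

Also $|\hat\mu|\lesssim1$, so $|\Theta|\lesssim u^{-2}$ and $|J|\lesssim\min(1,u(u+\tau)^\gamma)$. Using (12) to differentiate $J$, we obtain for $u\ge a$

$$
|(u\partial_u)^j(\Theta_t-\Theta_u)|\lesssim\frac{(u+\tau)^\beta}{u^2}+\frac{a(u+\tau)^\gamma}{u^3}.\tag{15}
$$

For $u\ge\tau/2$ the right side is $O(u^{\beta-2})$.

The incoming wave we want is

$$
\Theta_*=A(u-\tau)^4,\qquad(\partial_t-\partial_u)\Theta_*=0 .
$$

Fix a smooth $\varphi$ with $\varphi=0$ on $(0,1]$, $\varphi=1$ on $[2,\infty)$, and

$$
\int(y-1)^5\varphi'(y)\,dy=-1,\qquad\text{equivalently}\qquad\int_0^\infty(y-1)^4(1-\varphi(y))\,dy=0.\tag{16}
$$

The seven modes are

$$
\Pi_j=\partial_u^j(\Theta-\Theta_*)\big|_{u=\tau}\quad(0\le j\le4),
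$$

$$
M_0=\int\Theta\,\varphi\Bigl(\frac u\tau\Bigr)\Bigl(1+\frac{2a}{3u^2}\Bigr)du,\qquad M_4=\int\Theta\,\varphi\Bigl(\frac u\tau\Bigr)\frac{du}{u^4}.
$$

Set $\mathbf\Pi=\bigl((\tau^{j-4}\Pi_j)_{j\le4},\ \tau^{-5}M_0,\ \tau^{-1}M_4\bigr)\in\mathbb R^7$. We also write $M_2=\int\Theta\varphi(u/\tau)u^{-2}du$.

By Parseval, $M_j=\int\mu\phi_j\,ds$, where $\tau^{j+1}\phi_j(\tau\,\cdot)$ is bounded in the Schwartz class. Near $k=0$ we have $\hat\phi_0=2\pi(1+ak^2/6)$ and $\hat\phi_4=\pi k^4/8$. Hence

$$
\int(1,\ g_s,\ s^4)\,\phi_0=(2\pi,0,0),\qquad\int(1,\ g_s,\ s^4)\,\phi_4=(0,0,3\pi).\tag{17}
$$

At $t=0$ we have $\mu=\chi\,(\mu^p-c(0)g_s)$. This differs from the integral in (4) by a function that is bounded in the Schwartz class. So, for every $N$ and with all $u$-derivatives,

$$
\Theta(u,0)=\Theta^p(u)+O(u^N)\qquad(0<u\le2).\tag{18}
$$

The map $p\mapsto\mathbf\Pi(0)$ is affine. By (17) and (18), up to errors $O(T)$, its first five components are $p_0,\dots,p_4$. Its last two are $p_5$ and $p_6$ plus affine functions of $p_0,\dots,p_4$ with bounded coefficients. It is therefore invertible, and

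$$
|p|\lesssim1+|\mathbf\Pi(0)|.\tag{19}
$$

## 6. Closing the bootstrap

**Proposition 4.** *Suppose $B\le1$ on $[0,t_1]$ and $\mathbf\Pi(t_1)=0$. Then $|p|\lesssim\log(1/T)$, and the following hold on $[0,t_1]$:*

- (a) $|\Theta|\lesssim u^4$ *for* $u\ge\tau$;
- (b) $|M_0|\lesssim\tau^\beta$ *and* $|M_4|\lesssim\tau\log(1/\tau)$;
- (c) $\int_0^{u_0}|\Theta|\,du\lesssim\tau^{\gamma_1}u_0^2/(u_0+\ell)$ *for* $a\le u_0\le2\tau$;
- (d) $\int_0^{2\tau}|\Theta-\Theta_*|\,du\lesssim\tau^{\gamma_1}\ell$.

*Proof.* **Step 1: transport.** By (15), $|\dot\Pi_j|\lesssim\tau^{\beta-2-j}$. Since $\beta>5$, integrating back from $t_1$ gives $|\Pi_j|\lesssim\tau^{\beta-1-j}$. In particular $|p_j|\lesssim T^{\beta-5}$ for $j\le4$.

Since $\beta<6$, integrating (15) along the lines $u+t=\text{const}$ gives

$$
\partial_u^5\Theta(u,t)=\partial_u^5\Theta(u+t,0)+O(u^{\beta-6})\qquad(\tau/2\le u\le1).
$$

By (18), $\partial_u^5\Theta(\cdot,0)$ is $O(1/T)$ on $[2T,4T]$ and $O(1)$ on the rest of $[T/2,2]$. Taylor's formula at $u=\tau$ now gives (a). It also gives $|\Theta-\Theta_*|\lesssim\tau^{\beta-1}$ on $[\tau/2,2\tau]$.

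If $5\ell\le u\le\tau/2$, follow the characteristic backward until it reaches $u=\tau/2$ or $t=0$. Along it $\tau$ at most doubles. If it reaches $t=0$, it does so where the cutoffs in $\Theta^p$ equal $1$. By (15),

$$
|\Theta-\Theta_*|\lesssim\frac{\tau^\beta}u+\frac{a\tau^\gamma}{u^2}\qquad(5\ell\le u\le2\tau).\tag{20}
$$

**Step 2: the modes $M_0$ and $M_4$.** Test (10) against $\phi_0$. By (17), the terms with $c_1$ and $c_2$ vanish, and the term $-\frac53\tau^4$ gives $A\tau^4$. The term $\mathcal R$ gives $O(\tau^{\beta-1})$.

By (9), $|M_2|\lesssim\tau^{\gamma-1}$, so $\dot aM_2=O(\tau^{\beta-1})$. Terms containing both $a$ and a derivative of $\varphi$ are $O(a\tau^{\gamma-2})=O(\tau^{\beta-1})$. Thus

$$
\dot M_0=A\tau^4+\int\Theta\,\frac{u-\tau}{\tau^2}\varphi'\Bigl(\frac u\tau\Bigr)du+2\int\varphi\Bigl(\frac u\tau\Bigr)\Bigl[\frac a6k^3\hat\mu-k(1-e^{-ak})J\Bigr]dk+O(\tau^{\beta-1}).
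$$

By (16) and (20), the first two terms cancel up to $O(\tau^{\beta-1})$. This cancellation is what links the wave $\Theta_*$ to the law $a^2=\tau^5$.

In the third term, insert $\hat\mu=aJ-2J_k$ and integrate by parts. Up to $O(a\tau^{\gamma-2})$ it equals

$$
2\int\varphi\Bigl(\frac u\tau\Bigr)\Bigl[\frac{a^2k^3}6+ak^2-k(1-e^{-ak})\Bigr]J\,dk=O\Bigl(a^2\int_0^{2/\tau}k^3|J|\,dk\Bigr)=O(a^2).
$$

Hence $|\dot M_0|\lesssim\tau^{\beta-1}$. Testing against $\phi_4$ and using (a),

$$
\dot M_4=\int\Theta\,(\partial_t-\partial_u)\bigl(\varphi(u/\tau)u^{-4}\bigr)du+O(1+a\tau^{\gamma-6}+\tau^{\beta-5})=O(\log(1/\tau)).
$$

Integrating back from $t_1$ proves (b). The bound on $p$ follows from (19).

**Step 3: an energy for short waves.** Fix $t_2\le t_1$. Work on $[t_0,t_2]$, where $t_0=\max(0,t_2-\tau(t_2))$. On this interval $\tau,a,\ell$ vary by bounded factors. In estimates we use their values at $t_2$.

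For a constant $u_0\in[a,\tau/2]$, put

$$
q=(u/u_0)^{1/2}\chi(u/u_0)^2,\qquad\mathcal E=\int q\Theta^2du,\qquad\mathcal J=\int aqk^3J^2dk .
$$

Let $Q=qk^3(1-e^{-ak})$. Since $qk^{1/2}$ is nondecreasing in $k$, we have $kQ_k\ge Q$. Using (12) and the inequality $(1+y)(1-e^{-y})\ge y$,

$$
\int Q\,\Theta J\,du=2\int QJ(aJ-2J_k)\,dk=2\int(aQ+Q_k)J^2dk\ge2\mathcal J .
$$

By (14), $\int q|\Theta G|\,du\lesssim\tau^{\gamma+\beta}/\ell\le\tau^8$. Also $q_u\ge q/(2u_0)$ for $u\le u_0$. So (13) gives

$$
\dot{\mathcal E}\le-\frac{\mathcal E}{2u_0}-4\mathcal J+C\sup_{[u_0,2u_0]}\Theta^2+C\tau^8 .\tag{21}
$$

By Cauchy–Schwarz, $\int_0^{u_0}|\Theta|\,du\lesssim(u_0\mathcal E)^{1/2}$.

**Step 4: intermediate wavelengths.** Take $u_0=R:=\ell\tau^{-\kappa/2}$. By (20), $|\Theta|\lesssim\tau^{4-\varepsilon}$ on $[R,2\tau]$.

If $t_0=0$, then $\mathcal E(0)\lesssim R\tau^8$. Otherwise $\mathcal E(t_0)\lesssim R\tau^{2\gamma}$, and this is damped by the factor $e^{-\tau/(2R)}$. In both cases (21) gives $\mathcal E(t_2)\lesssim R\tau^{8-2\varepsilon}$. Hence

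$$
\int_0^R|\Theta|\,du\lesssim\tau^{4-\varepsilon-\kappa/2}\ell .
$$

With (20), this proves (d). It also proves (c) for $u_0\ge\ell\tau^{\kappa/8}$, because $4-\varepsilon-\frac34\kappa>\gamma_1$.

**Step 5: the shortest wavelengths.** Let $a\le u_0\le\ell\tau^{\kappa/8}$, and write $\mathcal E=\tau^{2\gamma}u_0^3a^{-1}y(t)$. By (12),

$$
\mathcal E=2\int J\,\bigl[aq\Theta+2\partial_k(q\Theta)\bigr]dk .
$$

Cauchy–Schwarz and (14) give

$$
\mathcal E^2\lesssim\mathcal J\,\frac{\tau^{2\gamma}}{a^2}\int_{1/u_0}^\infty(a^2+k^{-2})k^{-5}dk\lesssim\mathcal J\,\frac{\tau^{2\gamma}u_0^6}{a^2}.
$$

Thus $\mathcal J\gtrsim\tau^{2\gamma}y^2$. By (14) and (21),

$$
\frac{u_0^3}a\,\dot y\le-cy^2+C\tau^{\kappa/4}.
$$

If $t_0>0$, this yields $y(t_2)\lesssim\tau^{\kappa/8}+u_0^3/(a\tau)\lesssim\tau^{\kappa/8}$. If $t_0=0$, the same bound holds because $y(0)\lesssim\tau$ by (18). Therefore

$$
\int_0^{u_0}|\Theta|\,du\lesssim\tau^{\gamma+\kappa/16}u_0^2/\ell .
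$$

Since $\gamma+\kappa/16>\gamma_1$, this completes (c). ∎

**Lemma 5.** *Suppose that at some time $v$ is tempered, $\|v\|_{L^2\cap L^\infty}\lesssim T^{1-\varepsilon}$, and (a)–(d) hold. If $T$ is small, then $B\le\frac12$ at that time.*

*Proof.* Split the integral in (12) using $\varphi(u/\tau)$. Expanding the cosine and using (a),

$$
\int\Theta\varphi\cos\frac{2s}u\,du=M_0-\tfrac23M_2\,g_s+\tfrac23M_4s^4+O(s^6/\lambda)\qquad(|s|\le1).
$$

By (16) and (d), $\int\Theta(1-\varphi)\,du=O(\tau^{\gamma_1}\ell)$. Summing (c) over dyadic scales,

$$
\int_0^{2\tau}|\Theta|\,\Bigl|\cos\frac{2s}u-1\Bigr|\,du\lesssim\tau^{\gamma_1}\log(1/\tau)\,\frac{b^2}\rho .
$$

Combine these with (b) and divide by $g_s\sim\rho^2$. For $|s|\le1$ we get

$$
v=\text{const}+\frac{\mu_0}{g_s}+F,\qquad|\mu_0|\lesssim\tau^{\gamma_1}\ell,\qquad|F|\lesssim\lambda^{\gamma_1-\varepsilon}b^2\rho^{-3}.
$$

Here $\mu_0$ is independent of $s$, and $F$ is tempered. For $j\ge1$ we have $|D^j(1/g_s)|\lesssim b^2\rho^{-4}$. So (I) gives

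$$
|D^jv|\lesssim\lambda^{\gamma_1-2\varepsilon}b^2\rho^{-3}=\lambda^{0.03\kappa}\,e\,b^2\qquad(1\le j\le4).
$$

By (3), $e\lesssim\lambda^{1/4-\kappa}$. Hence there is $\lambda_0>0$, independent of $T$, such that the first quotient in $B$ is at most $\frac14$ wherever $\lambda\le\lambda_0$.

Where $\lambda\ge\lambda_0$, all weights are bounded below, and interpolation gives $|D^jv|\le C(\lambda_0)T^{1/2}$. The $L^2$ term in $B$ is $O(T^{1-\varepsilon})$. Taking $T$ small finishes the proof. ∎

## 7. Proof of Theorem 1

Fix $T$ small. Let $\mathcal U$ be the set of $(p,t)$ with $|p|<T^{-\varepsilon}$ and $0\le t<T$ for which the solution with data (4) exists and satisfies $B<1$ on $[0,t]$. By continuous dependence, $\mathcal U$ is relatively open in $\mathbb R^7\times[0,T)$, and $\mathbf\Pi$ is continuous on it.

Let $(p,t)\in\mathcal U$ be a zero of $\mathbf\Pi$. By Proposition 4 and Lemma 5,

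$$
|p|\le C\log(1/T),\qquad B\le\tfrac12\ \text{ on }[0,t].\tag{22}
$$

Condition (22) passes to limits with $t<T$, by continuous dependence and Lemma 2. So for every $t_1<T$, the zero set of $\mathbf\Pi$ in $\mathcal U\cap\{t\le t_1\}$ is compact. By homotopy invariance, the Brouwer degree of $\mathbf\Pi(\cdot,t)$ on the slice $\mathcal U_t$ is independent of $t$.

At $t=0$ the map is affine and invertible. Its zero $p^\sharp$ is $O(1)$, and $p^\sharp_j=O(T)$ for $j\le4$. For these data (b) is trivial, while (a), (c) and (d) follow directly from (18). Lemma 5 gives $p^\sharp\in\mathcal U_0$. So the degree is $\pm1$.

Hence for every $t<T$ some parameter satisfies (22). Let $t\uparrow T$ and take a convergent subsequence of these parameters. The solution with the limiting parameter exists on $[0,T)$ and satisfies $B\le\frac12$ throughout.

It remains to read off the asymptotics. At $x=0$ we have $\partial_x^2f_*=-2a^{-2}$ and $|v_{xx}|\lesssim\tau^{1/4-\kappa}a^{-2}$. Also

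$$
\max_s\frac{2s}{a+3s^2}=(3a)^{-1/2},\qquad|v_x|\lesssim\frac{eb^2}r\lesssim\frac{\lambda^{4-\kappa}}{\rho^4}\lesssim\tau^{-1-\kappa}.
$$

This proves statement 1.

By Lemma 2, $f_t$ is bounded and tempered. So $f(t)$ converges uniformly, and smoothly away from $0$. At a fixed small $x\ne0$, the bound on $v_x$ becomes $O(|x|^{-\kappa/3})$ in the limit, while $f_*\to40-|x|^{2/3}$. Integrating in $x$ gives

$$
f_T(x)=f_T(0)-|x|^{2/3}+O(|x|^{1-\kappa/3}).
$$

This proves statement 2. ∎
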